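\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{obs}{Observation}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\one}{\mathbf{1}}

\title{A sharp phase transition for the cover time of frogs on trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the frog model on $d$-ary trees with a Poisson$(\mu)$ number of frogs per vertex. A renewal inequality along one branch shows that, whenever the model on the infinite tree is transient, the probability of visiting a vertex decays exponentially with its depth. We then prove that, for every $d\ge2$, the cover time of the tree of height $n$ has a sharp phase transition at the critical density $\mu_c(d)$ for recurrence: it is $\exp(\Theta(\sqrt n))$ below $\mu_c(d)$ and $\Theta(n\log n)$ above it. We also locate the transition, showing that $\mu_c(d)/d\to1/e$.
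\end{abstract}

\maketitle

\section{Introduction}

This work shows that a single critical parameter governs the frog model on finite and on infinite $d$-ary trees. The starting point is a renewal inequality for the propagation of the process along one branch.

The frog model describes the spread of a rumor through a moving population. One active particle, or \emph{frog}, starts at the root of a graph, and every other vertex holds an independent Poisson$(\mu)$ number of sleeping frogs. Active frogs perform independent simple random walks in discrete time and wake all the frogs at the vertices they visit.

On an infinite tree, a basic question, raised in \cite{AMP}, is whether the model is \emph{recurrent}, meaning that the root is visited infinitely often, or \emph{transient}. After treating the model with one frog per vertex in \cite{HJJ17}, Hoffman, Johnson and Junge \cite{HJJ16} proved that on the $d$-ary tree there is $\mu_c(d)\in(0,\infty)$ such that the Poisson model is a.s.\ transient for $\mu<\mu_c(d)$ and a.s.\ recurrent for $\mu>\mu_c(d)$. Johnson and Junge \cite{JJ} obtained the bounds $0.24\,d\le\mu_c(d)\le2.28\,d$ for large $d$.

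On the tree of height $n$, the corresponding question, due to Benjamini (see \cite{Her}), is how long it takes to visit every vertex. Hermon \cite{Her} showed that, for fixed $d$ and $\mu$, this \emph{cover time} lies between $cn\log n$ and $e^{C\sqrt n}$ with high probability. Hoffman, Johnson and Junge \cite{HJJcover}, building on \cite{HJJspread}, proved that both extremes occur: the cover time is $\Theta(n\log n)$ if $\mu\ge Cd^2$ and $\exp(\Theta(\sqrt n))$ if $\mu\le cd$. Their work left open whether other regimes lie in between, whether the transition is sharp, and how it relates to recurrence. We prove that, for every $d$, the slow regime contains every $\mu<\mu_c(d)$ and the fast regime contains every $\mu>\mu_c(d)$.

Those earlier proofs of transience and of slow covering compare the frogs with a branching random walk. We follow instead the idea of Gallo and Rodriguez \cite{GR}, who studied frogs with geometric lifetime through the link, found in \cite{GGJR}, between rumor processes on $\mathbb N$ and renewal sequences. Our frogs live forever and move in all directions, so the process along a branch is not a renewal process. One inequality survives, however, and it is enough.

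Section \ref{sec:model} defines the model and states the results, and Section \ref{sec:app} compares them with known bounds. Section \ref{sec:renewal} is an interlude containing the renewal inequality and three related estimates. The main proofs are in Section \ref{sec:proofs}.

\section{Frog model on $d$-ary trees}\label{sec:model}

\subsection{Definition of the model}

Let $d\ge2$. In the tree $\TT_d$, with root $o$, every vertex has $d$ children. We write $|v|$ for the depth of $v$, $\bar v$ for its parent, and $T_v$ for the subtree formed by $v$ and its descendants. The finite tree $\TT_d^n$ consists of the vertices of depth at most $n$, and $\HH$ is the homogeneous tree of degree $d+1$. A simple random walk on $\HH$ hits a given vertex at distance $r$ with probability $d^{-r}$. The same holds on $\TT_d$ if that vertex is an ancestor of the starting point.

Every frog is given an independent simple random walk trajectory. The frogs that initially sleep in a set of vertices are its \emph{natives}. A \emph{chain} is a sequence of frogs, each of which visits the starting vertex of the next. The time $\tau(v)$ of the first visit to $v$ is the least total travel time of a chain that begins with an initially active frog and reaches $v$. The cover time of $\TT_d^n$ is $\mathcal C_n:=\max_v\tau(v)$.

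We use the following consequences freely. Adding frogs, or starting them earlier, can only decrease $\tau$. The set of visited vertices does not depend on the order in which frogs are moved. The time $\tau(v)$ is independent of the natives of $v$. Finally, if several active frogs together lead to a visit of $v$, then one of them does so alone.

An \emph{entry} into $T_w$ is a step from $\bar w$ to $w$. In the \emph{isolated} subtree $T_w$, we keep only the natives of $T_w$, including those of $w$, and stop every frog that reaches $\bar w$. Such a frog is \emph{absorbed}. Define
\begin{align*}
a_r&:=\PP(\text{a given vertex $r$ levels below $w$ is visited}),&&\text{with the natives of $w$ initially active},\\
\pi&:=\PP(\text{no frog is absorbed}),&&\text{with the natives of a ray initially active},
\end{align*}
both in the isolated subtree. Here a ray is an infinite descending path from $w$.

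\subsection{Results concerning the phase transition}

Our main result is the following.

\begin{thm}\label{thm:cover}
Fix $d\ge2$ and $\mu>0$. There are $c,C>0$, depending on $d$ and $\mu$, such that:
\begin{enumerate}[(i)]
\item if $\mu<\mu_c(d)$, then $\PP(e^{c\sqrt n}\le\mathcal C_n\le e^{C\sqrt n})\to1$;
\item if $\mu>\mu_c(d)$, then $\PP(cn\log n\le\mathcal C_n\le Cn\log n)\to1$.
\end{enumerate}
\end{thm}

The upper bound in (i) and the lower bound in (ii) are Hermon's \cite{Her}. We prove the other two. Both rest on the next theorem, which says that the transition on the infinite tree is sharp as well.

\begin{thm}\label{thm:sharp}
If $\pi=0$, the frog model on $\TT_d$ is a.s.\ recurrent. If $\pi>0$, the expected number of visits to the root is finite, and there are $C<\infty$ and $\gamma<1$ such that $a_r\le C\gamma^r$ for all $r$ and $\PP(\tau(v)<\infty)\le C\gamma^{|v|}$ for all $v$.
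\end{thm}

Our last result locates the critical parameter.

\begin{thm}\label{thm:e}
If $\mu/d+1/\mu\le1/e$, the frog model on $\TT_d$ is a.s.\ transient. Moreover,
\[
\lim_{d\to\infty}\frac{\mu_c(d)}d=\frac1e .
\]
\end{thm}

\begin{obs}
The proof of Theorem \ref{thm:cover}(i) shows that the expected fraction of leaves visited by time $e^{c\sqrt n}$ is exponentially small in $n$. We do not determine the cover time at $\mu=\mu_c(d)$.
\end{obs}

\section{Applications}\label{sec:app}

\subsection{Explicit ranges for the cover time}

Theorem \ref{thm:cover} turns every bound on $\mu_c(d)$ into a statement about finite trees. Combining it with Theorem \ref{thm:e}, and with the bound $\mu_c(2)\le3\log\frac{1+\sqrt5}2$ of \cite{JJ}, gives the following.

\begin{prop}
On the binary tree, $\mathcal C_n=\Theta(n\log n)$ with high probability if $\mu\ge1.444$. For every $\epsilon>0$ and all large $d$, with high probability as $n\to\infty$, $\mathcal C_n=\exp(\Theta(\sqrt n))$ if $\mu\le(1/e-\epsilon)d$ and $\mathcal C_n=\Theta(n\log n)$ if $\mu\ge(1/e+\epsilon)d$.
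\end{prop}

This closes the gap between the orders $d$ and $d^2$ in \cite{HJJcover}.

\subsection{Improved lower bounds for the critical density}

For $d\ge30$, Theorem \ref{thm:e} gives
\begin{equation}\label{eq:lower}
\mu_c(d)\ge\frac d{2e}\Big(1+\sqrt{1-4e^2/d}\Big).
\end{equation}
Table \ref{tab} compares this with the bound $(d-1)^2/(4d)$ that comes from branching random walks \cite{HJJ16}.

\begin{table}[h]
\[
\begin{array}{c|ccc}
d&\text{Known (2016)}&\text{Display \eqref{eq:lower}}&d/e\\\hline
50&12.00&15.07&18.39\\
100&24.50&33.83&36.78\\
1000&249.50&365.14&367.87
\end{array}
\]
\caption{Lower bounds for $\mu_c(d)$ and its asymptotic value, rounded down.}\label{tab}
\end{table}

\section{Interlude: A renewal inequality}\label{sec:renewal}

The first lemma is a last-renewal decomposition.

\begin{lem}\label{lem:renewal}
If $\pi>0$, then $\sum_{r\ge0}a_r\le1/\pi$.
\end{lem}

\begin{proof}
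Fix a ray $u_0=w,u_1,\ldots$ in the isolated subtree $T_w$. Let $Z_j$ be the event that $u_j$ is not visited when the natives of $u_0,\ldots,u_{j-1}$ are initially active, so that $Z_0$ is sure. This event depends only on natives outside $T_{u_j}$. Seen from $u_j$, the set $T_w\setminus T_{u_j}$ is part of a $d$-ary tree with root $u_{j-1}$, in which $u_{j-1},\ldots,u_0$ is the beginning of a ray. Hence $\PP(Z_j)\ge\pi$.

For $j\le n$, let $E_{j,n}$ be the event that the natives of $u_j$ lead to a visit of $u_n$ in the isolated subtree $T_{u_j}$, with $E_{n,n}$ sure. It has probability $a_{n-j}$ and is independent of $Z_j$. On $E_{j,n}$ none of $Z_{j+1},\ldots,Z_n$ occurs. The events $Z_j\cap E_{j,n}$, $0\le j\le n$, are therefore disjoint, and $\pi\sum_{r\le n}a_r\le1$.
\end{proof}

In the next lemma, each vertex holds an independent Poisson number of frogs, and those on some fixed set are initially active. Each frog is colored red or not, according to its own trajectory and its own independent coin.

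\begin{lem}\label{lem:poisson}
Let $N$ be the number of red frogs that are ever active. If $\PP(N=0)=0$, then $N=\infty$ a.s. Moreover, $\EE z^N\ge e^{-(1-z)\EE N}$ for $0\le z<1$.
\end{lem}

\begin{proof}
Let $\Lambda(A)$ be the mean number of red natives of a set $A$. Let $A_0$ be the activated set when the red frogs are deleted. Given $A_0$, its number of red natives is Poisson$(\Lambda(A_0))$. This number is at most $N$, and vanishes exactly when $N$ does. So $\PP(N=0)=\EE e^{-\Lambda(A_0)}$ and $\EE\Lambda(A_0)\le\EE N$. This gives the first claim and, by Jensen's inequality, the case $z=0$ of the second. For general $z$, let each red frog keep its color with probability $1-z$.
\end{proof}

Define $b_r$ as $a_r$, but with one additional active frog at $w$. Since $w$ has a native with probability $1-e^{-\mu}$, a union bound gives $a_r\le b_r\le a_r+a_r/(1-e^{-\mu})$.

\begin{lem}\label{lem:entries}
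Consider a system with finitely many frogs in which $T_w$ initially contains only sleeping frogs, in independent Poisson numbers with means at most $\mu$. Let $K$ be the number of entries into $T_w$. Then each vertex $r$ levels below $w$ is visited with probability at most $b_r\EE K$. If $\sum a_r<\infty$, then for every $\eta>0$ there is $C_\eta$, not depending on the system, such that
\begin{equation}\label{eq:sublinear}
\EE[\text{number of natives of $T_w$ that reach $\bar w$}]\le C_\eta+\eta\,\EE K .
\end{equation}
\end{lem}

\begin{proof}
After each entry, move the entering frog and those it wakes for as long as they stay in $T_w$. Given the past, this round visits the given vertex with probability at most $b_r$. Summing over the rounds gives the first claim. Hence the left side of \eqref{eq:sublinear} is at most $\frac\mu d\sum_r\min\{1,b_r\EE K\}$. Split this sum at an $R$ with $\frac\mu d\sum_{r>R}b_r\le\eta$.
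\end{proof}

The last lemma controls the effect of releasing new frogs inside a set that has already been visited. The bound is uniform in that set.

\begin{lem}\label{lem:release}
Suppose that $\sum a_r<\infty$ and $1<\theta<d$. Let $\sigma$ be a connected subset of $T_x$ containing $x$. Put Poisson$(\lambda(v))$ active frogs at each $v\in\sigma$, and a Poisson number of sleeping frogs, of mean at most $\mu$, at each vertex of $T_x\setminus\sigma$. Assume that these numbers are independent and have finite total mean. Stop all frogs at $x$. Then the expected number of stopped frogs is at most
\[
C\Big(1+\sum_v\lambda(v)\varphi(v)\Big),\qquad\varphi(v):=(\theta/d)^{|v|-|x|},
\]
where $C$ depends only on $d$, $\mu$ and $\theta$.
\end{lem}

\begin{proof}
Let $\partial:=\{w\notin\sigma:\bar w\in\sigma\}$ and $Q(v,w):=d^{-\mathrm{dist}(v,w)}$. For some $C_\theta\ge2$ and every $v\in T_x$,
\begin{equation}\label{eq:Q}
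\sum_{w\in\partial}Q(v,w)\le2,\qquad\sum_{w\in\partial}Q(v,w)\varphi(w)\le C_\theta\varphi(v).
\end{equation}
Indeed, a walk on $\HH$ from $v$ eventually stays in $T_w$ with probability at least $Q(v,w)/2$, and these events are disjoint for $w\in\partial$. For the second bound, at most $d^m$ vertices are reached from $v$ by $i$ steps up and $m$ steps down, so the sum is at most $\varphi(v)\sum_{i,m\ge0}\theta^{-i}(\theta/d)^m$.

For $w\in\partial$, let $f(w)$ be the expected number of natives of $T_w$ that reach $\bar w$. A walk from $v$ makes on average at most $2Q(v,w)$ entries into $T_w$. So \eqref{eq:sublinear} gives
\[
f(w)\le C_\eta+2\eta\sum_v\lambda(v)Q(v,w)+2d\eta\sum_{w'\in\partial}f(w')Q(w',w).
\]
Take $\eta=1/(4dC_\theta)$. By \eqref{eq:Q} and the symmetry of $Q$, the operator in the last term has norm at most $1/2$ both on $\ell^\infty(\partial)$ and on $\ell^1(\partial,\varphi)$. Since $f$ is bounded, iterating gives $f\le2C_\eta+f'$, where $f'\ge0$ and $\sum f'\varphi\le\sum\lambda\varphi$. The expected number of stopped frogs is
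\[
\sum_v\lambda(v)Q(x,v)+d\sum_{w\in\partial}f(w)Q(x,w)\le4dC_\eta+(1+d)\sum_v\lambda(v)\varphi(v).\qedhere
\]
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[{\bf Proof of Theorem \ref{thm:sharp}}]
Suppose that $\pi=0$. By Lemma \ref{lem:poisson}, activating the natives of a ray a.s.\ produces infinitely many absorbed frogs. A walk that is never absorbed visits every vertex of some ray, and that ray is independent of the natives. So the model on $\TT_d$ is a.s.\ recurrent. We also record that, if $k$ frogs start at $w$ in the isolated subtree, then
\begin{equation}\label{eq:infinite}
\PP(\text{only finitely many frogs are absorbed})\le d^{-k}.
\end{equation}

Suppose now that $\pi>0$. By Lemma \ref{lem:renewal} we have $\sum a_r<\infty$, and this is all we use below. Start one frog at a vertex $x$ of $\HH$, with natives everywhere, or at $x=o$ in $\TT_d$. Keep at first only the natives of a finite ball, and let $K$ be the total number of steps out of $x$. A frog that reaches $x$ leaves it on average at most twice. So \eqref{eq:sublinear} with $\eta=1/4$ gives
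\[
\EE K\le2\big(1+\mu+(d+1)C_{1/4}+\EE K/4\big).
\]
Thus $\EE K$ is bounded uniformly in the ball, and is finite in the full model. By Lemma \ref{lem:entries}, a vertex at distance $r\ge1$ from $x$ is visited with probability at most $Cb_{r-1}$.

Let $g_r$ be this probability on $\HH$, with $g_0=1$. Then $\sum g_r<\infty$ and $b_r\le g_r$, so it remains to show that $g_r$ decays exponentially. Stop all frogs at a vertex $y$ at distance $r$ from $x$, and let $f_r$ be the expected number stopped. Restarting them and using a union bound, we get $g_{r+s}\le f_rg_s$. Grouping the natives by their projection onto the path from $x$ to $y$, we get
\[
f_r\le d^{-r}+\mu\sum_{j<r}d^{\,j-r}\sum_{i\ge j}g_i\longrightarrow0 .
\]
So $f_r<1$ for some $r$, and exponential decay follows.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:cover}(i)}]
We replace reflection at the leaves by reserves of frogs that are released after a delay. We then move the reserves up the tree in stages, doubling the delay each time. An induction that trades levels for doublings of time is also used in \cite{HJJcover}. Here each doubling is paid for by a small increase of the density on the levels just crossed.

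Fix $\nu\in(\mu,\mu_c(d))$. At density $\nu$, Theorem \ref{thm:sharp} gives $b_r\le C_0\gamma^r$ for some $C_0\ge1$ and $\gamma<1$. Choose $\theta>1$ with $\theta^4\gamma\le1$ and $\theta^9\le d$, and an integer $A$ with $\theta^A>8^3$. Put
\[
J:=\big\lfloor\sqrt{n/(6A)}\big\rfloor,\quad t:=2^J,\quad k:=AJ,\quad\ell_j:=n-3kj,\quad M_j:=t^3+j\nu n,\quad M:=2t^3 .
\]
Then $\ell_J\ge n/2$. We take $n$ large, so that $M_J\le M$ and $2C_0M^3\le\theta^k$. Fix $y$ with $|y|=\lfloor n/3\rfloor$, and let $H:=\{\tau(y)<t\}$.

For $0\le j\le J$, \emph{system $j$} lives on the infinite tree $\TT_d$ and is defined as follows.
\begin{itemize}
\item One frog is active at the root. Sleeping frogs have density $\mu$ on levels $1,\ldots,\ell_j$, density $\nu$ on levels $\ell_j+1,\ldots,n$, and density $0$ below.
\item Frogs move instantaneously: a frog that starts at time $s$ visits its whole range at time $s$.
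\item Each vertex $x$ of level $\ell_j$ has a \emph{reserve} of Poisson$(M_j)$ frogs, which start from $x$ at time $\tau(x)+2^j$.
\end{itemize}
Let $P_j$ be the probability of $H$ in system $j$. In system $J$ no reserve starts before time $t$. So $P_J\le C\gamma^{n/3}$, by Theorem \ref{thm:sharp} at density $\nu$.

\smallskip
\emph{Step 1: on $\TT_d^n$ we have $\PP(H)\le P_0+d^{-n}$.} Give each leaf $z$ a list of independent walks from $z$, each run until its next visit to a leaf, and let successive departures from $z$ use them in order. By reversibility, the number of natives whose trajectories hit $z$ in fewer than $t$ steps is Poisson with mean at most $\mu t$. So, except with probability $e^{-ct}$, at most $t(1+2\mu t)$ walks of the list are used before time $t$.

In system $0$, the number of reserve frogs at $z$ whose first step is upward is Poisson$(t^3/(d+1))$. Use the initial pieces of their trajectories as the first walks of the list. Except with probability $2d^ne^{-ct}\le d^{-n}$, they supply all the walks used at all the leaves. A walk of the list of $z$ reaches no other vertex before time $\tau(z)+1$. By induction on time, every vertex visited in $\TT_d^n$ before time $t$ is then visited at least as early in system $0$.

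\smallskip
\emph{Step 2: reduction to one subtree.} Systems $j$ and $j+1$ differ only in the subtrees $T_z$ with $|z|=\ell_{j+1}$. We change these one at a time. We will show that each change, from an \emph{old} system to a \emph{new} one, satisfies
\begin{equation}\label{eq:switch}
\PP^{\rm old}(H)\le\PP^{\rm new}(H)+d^{-2n}.
\end{equation}
There are at most $d^n$ changes in all. Hence $\PP(H)\le C\gamma^{n/3}+2d^{-n}$ on $\TT_d^n$, which proves (i).

Fix $j$ and $z$. Write $\ell:=\ell_j$, $D:=2^j$ and $s:=\tau(z)+D$. The \emph{base} system is the old one with the reserves in $T_z$ replaced by a single Poisson$(M_{j+1})$ reserve at $z$, starting at time $s+D$. The old and base systems agree before time $s$. Let $\mathcal F$ be their history strictly before $s$, and let $\sigma$ be the part of $T_z$ visited in that history. We may work on $\{s<\infty\}$.

For a finitely supported $\lambda\ge0$ on $\sigma$, add to the base system independent Poisson$(\lambda(x))$ numbers of frogs, starting from each $x$ at time $s$. Let $\Phi(\lambda)$ be the resulting probability of $H$ given $\mathcal F$. The added frogs bring about $H$ only if one of them does so alone. Therefore
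\begin{equation}\label{eq:Phi}
1-\Phi(\lambda)=\EE^{\rm base}\Big[\one_{H^c}\exp\Big(-\sum_x\lambda(x)h(x)\Big)\,\Big|\,\mathcal F\Big],
\end{equation}
where $h(x)$ is the probability, given all the frogs of the base system, that one frog added at $x$ at time $s$ brings about $H$. In particular, $\Phi$ is increasing and concave.

Let $\sigma_i$ be the part of $\sigma$ on level $i$. We claim that
\begin{equation}\label{eq:old}
\PP^{\rm old}(H\mid\mathcal F)\le\Phi(M_j\one_{\sigma_\ell}).
\end{equation}
In the old system, the reserves on $\sigma_\ell$ start no earlier than $s$, and the other reserves in $T_z$ start no earlier than $s+D$. Advance them to these two times, and also wake all remaining natives of $T_z$ at time $s+D$. The frogs started at time $s+D$ then matter only after they reach $z$. The number that do so is dominated by an independent Poisson$(M_j+\nu n)$ variable, which is the reserve of the base system. This proves \eqref{eq:old}.

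\smallskip
\emph{Step 3: the set $\sigma_\ell$ is sparse.} Let $I:=\{\ell-3k+1,\ldots,\ell-2k\}$. Let $G\in\mathcal F$ be the event that, for every $x\in T_z$ with $|x|\in I$, at most a fraction $1/(M\theta^{3k})$ of the level-$\ell$ descendants of $x$ lie in $\sigma$. We show that $\PP(G^c)\le d^{-2n}$.

Consider $w\in T_z$ with $|w|=\ell-k$. A walk spends a bounded expected time on each level. By reversibility, the probabilities of hitting $w$ from the vertices of one level therefore have a bounded sum. So, even if all natives and reserves were active, the number of them hitting $w$ would be Poisson with mean at most $CM$. Each visits $w$ a number of times with a geometric tail. By the exponential Markov inequality, there are at most $M^2$ entries into $T_w$, except with probability $e^{-M}$.

Let successive entries into $T_w$ follow a list of independent walks from $w$, stopped at $\bar w$. Let $X_w$ be the fraction of the level-$\ell$ descendants of $w$ that are visited in the isolated subtree when the first $M^2$ of these walks are active. The $X_w$ are i.i.d., take values in $[0,1]$, and satisfy
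\[
\EE X_w\le M^2C_0\gamma^k\le\frac1{2M\theta^{3k}}.
\]
Each $x$ with $|x|\in I$ has at least $d^k$ such descendants $w$, and $1/(2M\theta^{3k})\ge\theta^{-4k}$. By Hoeffding's inequality, the average of their $X_w$ exceeds $1/(M\theta^{3k})$ with probability at most $\exp(-2d^k\theta^{-8k})\le e^{-M}$. Thus $\PP(G^c)\le2d^{3k}e^{-M}\le d^{-2n}$ for large $n$.

\smallskip
\emph{Step 4: averaging over levels.} We claim that there is a constant $C_1$ such that, on $G$,
\begin{equation}\label{eq:level}
\Phi(M_j\one_{\sigma_\ell})\le\Phi(C_1\one_{\sigma_i})\qquad\text{for every }i\in I.
\end{equation}
Move the frogs added on $\sigma_\ell$, and those they wake, stopping each one when it reaches level $i$. Let $N_x$ be the number stopped at $x\in\sigma_i$. Given $\mathcal F$, the $N_x$ are independent. On $G$, Lemma \ref{lem:release} applies in $T_x$ at density $\nu$ with $\sum\lambda\varphi\le1$, so $\EE[N_x\mid\mathcal F]\le C_1$.

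Frogs that are not stopped have no further effect, because $T_x$ contains neither $y$ nor a reserve. Now put fresh sleeping frogs on the vertices emptied by this operation, which can only help $H$. What remains is the base system with $N_x$ frogs added at each $x$, independently of it. The conditional probability of $H^c$ is then given by \eqref{eq:Phi} with the exponential replaced by $\prod_x(1-h(x))^{N_x}$. Lemma \ref{lem:poisson} now gives \eqref{eq:level}.

For large $n$ we have $C_1/k\le\nu-\mu$. Averaging \eqref{eq:level} over $i$ and using concavity, we obtain, on $G$,
\[
\PP^{\rm old}(H\mid\mathcal F)\le\frac1k\sum_{i\in I}\Phi(C_1\one_{\sigma_i})\le\Phi\Big((\nu-\mu)\sum_{i\in I}\one_{\sigma_i}\Big).
\]
The new system contains the base system together with Poisson$(\nu-\mu)$ extra natives at each vertex of $T_z$ on the levels in $I$. Those on $\sigma$ are woken before time $s$. So the right side has expectation at most $\PP^{\rm new}(H)$, and \eqref{eq:switch} follows.
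\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:cover}(ii)}]
By Theorem \ref{thm:sharp} we have $\pi=0$, so \eqref{eq:infinite} holds. We upgrade this by induction on the height: a subtree that receives $k$ frogs sends $2k$ frogs to a neighboring subtree in time $O(k)$, except with probability exponentially small in $k$. As in \cite{HJJcover}, we then pass frogs along the subtrees that hang from the path to a leaf. Put
\[
\rho:=\frac1{(d+1)^2},\qquad p:=\frac1{8(d+1)},\qquad\alpha:=\frac{p^2}{32d},\qquad B:=\Big\lceil\frac{2^{11}(d+1)}{\rho\mu p}\Big\rceil,\qquad C_2:=\frac3{1-e^{-\alpha}} .
\]
Consider an isolated subtree $T_w$ of height $h$, with a list of independent walks from $w$. Mark each native independently with probability $\rho$. Let $U_h(k,s)$ be the number of marked natives absorbed by time $s$ when the first $k$ walks of the list start at time $0$.

Choose an integer $K$ so large that
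\begin{equation}\label{eq:K}
\sum_{i\ge0}C_2e^{-\alpha2^iK}\le\frac16,\qquad\sum_{i\ge0}C_2e^{-\alpha\max\{K,\lfloor d^i/(4B)\rfloor\}}\le\frac16,\qquad\EE[\xi;\xi>K]\le\frac1{96B},
\end{equation}
the last for every integer variable $\xi$ with $\PP(\xi>m)\le C_2e^{-\alpha m}$ for all integers $m\ge0$. Up to time $h$, the subtree of height $h$ behaves as the infinite one. So by \eqref{eq:infinite} there is $h_0\ge1$ such that
\begin{equation}\label{eq:seed}
\PP(U_h(k,h_0)<2K)\le\tfrac32\,2^{-k}\qquad\text{for }1\le k\le K,\ h\ge h_0.
\end{equation}
Set $L:=200Bd^{h_0}$ and $\kappa(h):=\max\{K,\lfloor d^{h-h_0}/(4B)\rfloor\}$. Let $s_k:=h_0$ for $k\le K$ and $s_k:=Lk$ for $k>K$. Call $k$ \emph{bad} for the subtree if $U_h(k,s_k)<2k$. We will prove that
\begin{equation}\label{eq:bad}
\PP(k\text{ is bad})\le3e^{-\alpha k}\qquad\text{for }h\ge h_0,\ 1\le k\le\kappa(h).
\end{equation}
The \emph{threshold} $\xi$ of the subtree is the least positive integer such that no integer in $[\xi,\kappa(h)]$ is bad. Under \eqref{eq:bad}, $\PP(\xi>m)\le C_2e^{-\alpha m}$.

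\smallskip
\emph{Step 1: a relay along a path.} Let $u_1,\ldots,u_{m+1}$ be a descending path of vertices of degree $d+1$. Let $w_i$ be a child of $u_i$ off the path, and suppose that $T_{w_i}$ has height $h_i\ge h_0$ for $1\le i\le m$. For these $i$, let successive entries into $T_{w_i}$ use its list. Mark a native of $T_{w_i}$ if its first two steps after reaching $u_i$ are to $u_{i+1}$ and $w_{i+1}$, which has probability $\rho$. The thresholds $\xi_1,\ldots,\xi_m$ are then independent.

Suppose that $\xi_i\le\kappa(h_i)$ for all $i$, and that $T_{w_1}$ has had at least $\max_j2^{1-j}\xi_j$ entries. We claim that at least $2\xi_m$ marked natives of $T_{w_m}$ reach $w_{m+1}$ within a further time
\begin{equation}\label{eq:relay}
(h_0+2)m+4L\sum_{j=1}^m\xi_j\one\{\xi_j>K\}.
\end{equation}
Put $k_i:=\max_{j\ge i}\lceil2^{i-j}\xi_j\rceil$. Then $\xi_i\le k_i\le\kappa(h_i)$ and $2k_i\ge k_{i+1}$. So $k_i$ entries into $T_{w_i}$ produce $2k_i\ge k_{i+1}$ entries into $T_{w_{i+1}}$ within time $s_{k_i}+2$. Moreover,
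\[
k_i\one\{k_i>K\}\le2\sum_{j\ge i}2^{i-j}\xi_j\one\{\xi_j>K\}.
\]
Summing over $i$ gives \eqref{eq:relay}. The same argument applies if $\xi_m$ is replaced by any integer in $[\xi_m,\kappa(h_m)]$.

\smallskip
\emph{Step 2: linear spread.} Assume \eqref{eq:bad} for all heights below $h$. Start one frog at the root of an isolated subtree of height at most $h$. Let $v$ lie $m\ge1$ levels below this root and at least $h_0$ levels above the leaves. We claim that
\begin{equation}\label{eq:spread}
\PP\big(\tau(v)\le(h_0+3+L/(4B))\,m\big)\ge p .
\end{equation}
Let $u_0,\ldots,u_m=v$ be the path from the root, with side children $w_i$ and marks as above. With probability $1/(d+1)$ the frog steps to $w_0$. By \eqref{eq:seed} with $k=1$, with conditional probability at least $1/4$ there are then $2K$ entries into $T_{w_1}$ by time $h_0+3$. Independently, by \eqref{eq:K} and Markov's inequality, with probability at least $1/2$ the thresholds $\xi_1,\ldots,\xi_{m-1}$ satisfy
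\[
\xi_j\le2^{j-1}K\ \text{ and }\ \xi_j\le\kappa(h_j)\ \text{ for all }j,\qquad4\sum_j\xi_j\one\{\xi_j>K\}\le\frac m{4B}.
\]
Step 1 now gives \eqref{eq:spread}.

\smallskip
\emph{Step 3: proof of \eqref{eq:bad}.} For $k\le K$ use \eqref{eq:seed}. Let $K<k\le\kappa(h)$, and assume \eqref{eq:bad} for smaller heights. Count levels from $w$. Put $h':=h-h_0$ and $N:=Bk\le d^{h'}/4$, and define $r<h'$ by $d^r\le k<d^{r+1}$. The level of a walk has drift at least $1/3$ until it reaches the leaves. Hence, for $m\le h$,
\begin{equation}\label{eq:walk}
\PP(\text{a walk from $w$ reaches level $m$ within $12m$ steps and before absorption})\ge1/4 .
\end{equation}

If $h'\ge r+N$, let $W$ be the union of levels $r+1,\ldots,r+N$. Otherwise let $W$ be level $h'$. With probability at least $1/8$, a walk from $w$ visits $W$ at least $N$ times before absorption and before time $Lk/2$. In the first case this follows from \eqref{eq:walk}. In the second, the walk reaches $W$ within $24N$ steps with probability at least $1/4$. Each later excursion from $W$ ends in absorption with probability at most $d^{-h'}$. Its mean length is at most $2d^{h_0}$, by the formula for mean return times. So, with conditional probability at least $1/2$, the walk completes $N$ excursions within $8d^{h_0}N$ steps.

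Let $q(v)$ be the probability that a walk from $v$ is absorbed within $Lk/2$ steps. Reversing paths, we obtain
\[
q(W):=\sum_{v\in W}q(v)\ge\frac N{8(d+1)}.
\]

Reveal the $k$ initial walks one by one, up to their first visit to level $r$. While fewer than half of the vertices of that level have been found, each walk finds a new one within $12r$ steps with probability at least $1/8$, by \eqref{eq:walk}. So at least $d^r/16$ vertices $z$ are found, except with probability $e^{-k/128}$. For each of them, run the isolated subtree $T_z$ from the walk that found it. These processes are independent.

Let $Y_z$ be the sum of $q(v)$ over the $v\in W\cap T_z$ that this process visits within the time allowed in \eqref{eq:spread}. Then $0\le Y_z\le d^{-r}q(W)$ and $\EE Y_z\ge pd^{-r}q(W)$. By Hoeffding's inequality, $\sum_zY_z\ge pq(W)/32$, except with probability $e^{-p^2d^r/32}\le e^{-\alpha k}$. All the vertices counted are visited by time $12r+(h_0+3+L/(4B))N\le Lk/2$. Therefore, with probability at least $1-2e^{-\alpha k}$,
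\[
S:=\rho\mu\sum_vq(v)\one\{\tau(v)\le Lk/2\}\ge\frac{\rho\mu p\,q(W)}{32}\ge8k .
\]

Let $U\le U_h(k,Lk)$ count the marked natives that are woken by time $Lk/2$ and absorbed within $Lk/2$ steps. Reveal the natives of the vertices in order of activation. Each vertex $v$ with $\tau(v)\le Lk/2$ adds to $U$ a conditionally Poisson$(\rho\mu q(v))$ amount. So $\exp(-U+(1-e^{-1})S)$ has mean one, and $\PP(U<2k,\,S\ge8k)\le e^{-3k}$. This proves \eqref{eq:bad}.

\smallskip
\emph{Step 4: covering $\TT_d^n$.} Let $k^*:=\lceil\Gamma n\log n\rceil$, with $\Gamma$ a large constant. Let $E$ be the event that every subtree rooted at level $2$ has had $k^*$ entries by time $20Lk^*$. We first show that $\PP(E)\to1$.

Take two siblings $w,w'$ at level $2$, and fix $k_0$. By recurrence, $T_w$ has had $k_0$ entries by time $n$ with probability tending to one. A frog leaving one of the two subtrees steps into the other with probability $1/(d+1)\ge\rho$, so we may arrange that marked natives do so. If both thresholds are at most $k_0$, the two subtrees alternately double each other's number of entries, a doubling from $k$ taking time at most $s_k+2$. Both numbers then reach $k^*$ by time $20Lk^*$. Letting $n\to\infty$ and then $k_0\to\infty$ gives $\PP(E)\to1$.

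Now fix a leaf $y$, with path $o=u_0,\ldots,u_n=y$ and side children $w_i$. Let $h$ be the least height with $\kappa(h)\ge k^*$, so that $d^h\le Ck^*$, and let $m:=n-h-1$. The thresholds of $T_{w_1},\ldots,T_{w_m}$ are independent with exponential tails. Hence $\sum_j\xi_j\le k^*$, except with probability $C^ne^{-\alpha k^*/2}\le d^{-2n}$. On this event and $E$, apply Step 1 with $k^*$ in place of $\xi_m$. It shows that $2k^*$ marked natives of $T_{w_m}$ reach $w_{m+1}$ by time $Ck^*$. These frogs can be chosen using only the natives and the list of $T_{w_m}$. From $w_{m+1}$ until they reach $u_m$, they follow independent walks.

Each of them steps to $u_{m+1}$ with probability $1/(d+1)$. By gambler's ruin, a walk from a vertex whose projection on the path is $u_{m+i}$ hits $y$ before $u_m$ with probability $i/(h+1)$. There are at most $2d^{h+1-i}$ such vertices. A walk from $u_{m+1}$ visits each of them on average at most $d+1$ times before reaching $u_m$. So this walk hits $y$ first with probability $1/(h+1)$, and given that it does, its mean hitting time is at most $2(d+1)\sum_{i\ge1}id^{h+1-i}\le Cd^h$.

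Each of the $2k^*$ frogs therefore hits $y$ within $Ck^*$ steps with probability at least $1/(2(d+1)(h+1))$. For large $n$ we have $h+1\le3\log n$. So, if $\Gamma$ is large, the probability that they all fail is at most $d^{-2n}$. A union bound over the leaves gives $\PP(\mathcal C_n>Ck^*)\le\PP(E^c)+2d^{-n}\to0$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:e}}]
\emph{Transience.} In the isolated subtree $T_w$, activate the natives of $w$, and keep only the natives at most $m$ levels below $w$. Let $a_r^{(m)}$ be the corresponding version of $a_r$. The expected number of absorbed frogs is
\[
S_m:=\frac\mu d\sum_{r=0}^ma_r^{(m)}.
\]
Steps from $w$ are uniform, so $S_m$ is also the expected number of entries into $T_u$ for a given child $u$ of $w$. Applying Lemma \ref{lem:poisson} with the natives of $T_u$ deleted gives $a_1^{(m)}\le1-e^{-S_m}$.

Let $v\in T_u$ lie $r$ levels below $w$, where $2\le r\le m$. Let $\mathcal B$ consist of $v$ and of the vertices from which a chain of natives of $T_u\setminus\{u\}$, stopped at $w$, reaches $v$. Given $\mathcal B$, let $\beta$ be the probability that a walk from $u$ hits $\mathcal B$ before $w$. Let $F$ be the event that the trajectory of some native of $u$ does so. Then
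\[
\PP(F)=\EE(1-e^{-\mu\beta})=a_{r-1}^{(m-1)},
\]
and $F$ is independent of the event that $u$ is visited.

If $v$ is visited and $F$ fails, then the first visit to $\mathcal B$ is made by a frog that has entered $T_u$ from $w$. Conditioning on $\mathcal B$ and $F^c$ affects the natives outside $\mathcal B$ only by removing those natives of $T_u$ that hit $\mathcal B$ before $w$. So the conditional mean number of entries up to the first visit to $\mathcal B$ is at most $S_m$, and each entry hits $\mathcal B$ with probability $\beta$. Using $xe^{-x}\le1-e^{-x}$, we get
\[
a_r^{(m)}\le a_1^{(m)}\PP(F)+S_m\EE[\beta e^{-\mu\beta}]\le\big(1-e^{-S_m}+S_m/\mu\big)\,a_{r-1}^{(m-1)} .
\]
The resulting bound also holds for $r=1$. Summing over $r$,
\[
S_m\le\mu/d+\big(1-e^{-S_m}+S_m/\mu\big)S_{m-1}.
\]

Suppose that $\mu/d+1/\mu\le1/e$. The convex function $\psi(S):=S-1+e^{-S}-S/\mu$ has $\psi(0)=0$ and $\psi(1)\ge\mu/d$, so $\psi(S)>\mu/d$ for $S>1$. If $S_{m-1}\le1$, then $\psi(S_m)\le\mu/d$, and hence $S_m\le1$. Since $S_0=\mu/d\le1$, we conclude that $\sum a_r\le d/\mu$. The proof of Theorem \ref{thm:sharp} then gives transience. In particular, $\liminf\mu_c(d)/d\ge1/e$.

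\smallskip
\emph{Recurrence.} Fix $c\in(1/e,1)$ and let $\mu=c(d+1)$. For $\lambda\ge0$, consider the following epidemic among $d$ individuals. Individual $1$ is infected. Each other individual is infected from outside with probability $1-e^{-c}$, and by each infected individual with probability $1-e^{-\lambda/d}$, all independently. Let $R$ be the number never infected.

Johnson and Junge \cite[Sections 2 and 3.1]{JJ} construct a random variable $V$, stochastically smaller than the number of visits to the root, with the following property. If $V$ dominates Poisson$(\lambda)$, then it dominates the Poisson law of mean
\[
\lambda+c-\log\EE e^{\lambda R/d}.
\]
It thus suffices to show that $\sup_{\lambda\ge0}\EE e^{\lambda R/d}<e^c$ for large $d$, since iteration from $\lambda=0$ then gives $V=\infty$ a.s. By Sellke's construction \cite{Sel}, with i.i.d.\ standard exponential variables $E_2,\ldots,E_d$, we may realize $R$ so that
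\begin{equation}\label{eq:sellke}
R=\#\{i:E_i>c+\lambda(1-R/d)\}.
\end{equation}

We first treat large $\lambda$. If $R<d/2$, then $R\le\#\{i:E_i>\lambda/2\}$. So, for $d\ge4$,
\[
\EE[e^{\lambda R/d};R<d/2]\le\exp\big(de^{-\lambda/2}(e^{\lambda/d}-1)\big)\le\exp(\lambda e^{-\lambda/4}).
\]
A union bound in \eqref{eq:sellke} gives
\[
\EE[e^{\lambda R/d};R\ge d/2]\le\sum_{r\ge d/2}\binom{d-1}re^{-cr-\lambda r(d-1-r)/d}\le e^{-cd/2}(1+e^{-\lambda/2})^d .
\]
Hence there is $\lambda_0$ such that $\EE e^{\lambda R/d}\le e^{c/2}$ for all $\lambda\ge\lambda_0$ and all large $d$.

Now let $\lambda\le\lambda_0$. By \eqref{eq:sellke} and the Glivenko--Cantelli theorem, $\zeta=R/d$ solves $\zeta=e^{-c-\lambda(1-\zeta)}$ up to an error that tends to zero in probability, uniformly in $\lambda$. For an exact solution $\zeta\in[0,1]$, the number $x:=\lambda\zeta\le\lambda$ satisfies
\[
xe^{-x}=e^{-c}\lambda e^{-\lambda}.
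\]
This excludes $x\ge1$, because $xe^{-x}$ decreases on $[1,\infty)$. It also gives $xe^{-x}\le e^{-c-1}<ce^{-c}$, so $x<c$. By compactness there is $\delta>0$ such that $\PP(\lambda R/d>c-2\delta)\to0$, uniformly in $\lambda\le\lambda_0$. So $\EE e^{\lambda R/d}\le e^{c-\delta}$ for these $\lambda$ and all large $d$.

The model is therefore recurrent for all large $d$. Letting $c\downarrow1/e$ gives $\limsup\mu_c(d)/d\le1/e$.
\end{proof}

\end{document}
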